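\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\calO}{\mathcal O}\newcommand{\calX}{\mathcal X}
\newcommand{\calY}{\mathcal Y}\newcommand{\calW}{\mathcal W}
\newcommand{\calL}{\mathcal L}\newcommand{\calH}{\mathcal H}
\newcommand{\gp}{\mathfrak p}\newcommand{\gP}{\mathfrak P}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\title{On the Wieferich primes and the $p$-adic zeros\\
of the Tribonacci and $k$-bonacci sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
{\footnotesize\tableofcontents}

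\section{Introduction}

Let $P\in\Z[X]$ be a monic separable polynomial with $P(0)=\pm1$ and roots
$\lambda_1,\dots,\lambda_k$, and let
$$
U(n)=c_1\lambda_1^n+\dots+c_k\lambda_k^n\qquad(n\in\Z)
$$
be a non-zero sequence of integers. Our main example is the
\textit{$k$-bonacci sequence} $T_k$, for which $P$ is
$$
P_k(X)=X^k-X^{k-1}-\dots-X-1
$$
and $T_k(2-k)=\dots=T_k(0)=0$, $T_k(1)=1$. For $k=2$ and $k=3$ these are the
Fibonacci and the Tribonacci numbers.

Say that $U$ has a \textit{Marques--Lengyel formula} at a prime $p$ if there
is a modulus $Q$ such that, on each class modulo $Q$ and with finitely many
exceptions, $\nu_p(U(n))$ is either constant or of the form
$\kappa+\mu\nu_p(n-a)$ with $a\in\Q$. Marques and Lengyel~\cite{ML} found such
a formula for $T_3$ at $p=2$ and expected one at every prime. Bilu, Luca,
Nieuwveld, Ouaknine and Worrell~\cite{BLNOW} refuted this and proposed a
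replacement.

\begin{conjecture}[Conjecture 10.1 from~\cite{BLNOW}]\label{conj}
The primes at which $T_3$ has a Marques--Lengyel formula with all $a\in\Z$ have
positive lower density. So do the primes at which it has no Marques--Lengyel
formula.
\end{conjecture}

Here is the mechanism behind the second assertion. Let $p$ be an odd prime not
dividing the discriminant of $P$, and let $N=N_p$ be the least positive integer
with $\lambda_i^N\equiv1\pmod p$ for all $i$. For $0\le\ell<N$ the function
$$
f_\ell(z)=\sum_i c_i\lambda_i^\ell\exp\bigl(z\log\lambda_i^N\bigr)
\qquad(z\in\Z_p)
$$
interpolates $U(\ell+Nz)$. A pair $(\ell,z)$ with $f_\ell(z)=0$ is a
\textit{$p$-adic zero} of $U$, and it is \textit{irrational} if $z\notin\Q$.
One irrational zero rules out a Marques--Lengyel formula. Indeed, take distinct
integers $n\equiv\ell\pmod N$, all in one class modulo $Q$, that tend
$p$-adically to $\ell+Nz$. Then $\nu_p(U(n))\to\infty$, which forces
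$a=\ell+Nz$. By Hensel's Lemma, $f_\ell$ has a zero as soon as
\begin{equation}\label{ehensel}
p\mid U(\ell),\qquad U(\ell+N)\not\equiv U(\ell)\pmod{p^2},
\end{equation}
because $f_\ell(z)/p$ then reduces modulo $p$ to a polynomial of degree~$1$;
see \cite[Sections 7 and 8]{BLNOW}.

The heuristic in~\cite{BLNOW} takes for granted that the second condition
in~\eqref{ehensel} usually holds. This conceals an old problem. Call $p$ a
\textit{Wieferich prime} for $P$ if
$$
\lambda_i^N\equiv1\pmod{p^2}\qquad(i=1,\dots,k).
$$
For $P_k$ this means that $T_k$ has the same period modulo $p^2$ as modulo $p$;
the question goes back to Wall~\cite{Wa} when $k=2$. At such a prime
\eqref{ehensel} fails for every $\ell$.

Wieferich primes should be very rare, but for a long time even the infinitude
of the other primes was available only through the $abc$ conjecture. See
Silverman~\cite{Si} for rational bases, and Baker, Luca and Porrill~\cite{BLP}
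for $T_3$. Very recently Bachmann~\cite{Ba}, adapting a determinant of
Matsusaka~\cite{Mat}, proved directly that $2^{p-1}\not\equiv1\pmod{p^2}$ for
infinitely many $p$. Ogarko~\cite{Og} obtained lower density $0.336$ for these
primes, and Nishibuchi~\cite{Ni} obtained $0.0407$ for the non-Wieferich primes
of $P_2$. Their proofs express the Fermat quotient as a sum of reciprocals over
an interval, which relies on $2$ and the golden ratio being cyclotomic numbers.
The roots of $P_k$ with $k\ge3$ lie in no abelian field. We give a method that
does not need them to.

\begin{theorem}\label{thtrib}
The primes that are not Wieferich for the Tribonacci polynomial $P_3$ have
lower density at least $1/40$.
\end{theorem}

For large $k$ the method comes arbitrarily close to the expected density.

\begin{theorem}\label{thk}
The Wieferich primes for $P_k$ have upper density at most
$$
\frac{24\log(13k)}{k}.
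$$
The non-Wieferich primes have positive lower density for every $k\ge85$.
\end{theorem}

Both theorems are unconditional. They are cases of Theorem~\ref{thmain}, which
says, roughly, that a group containing many solutions of a unit equation has
few Wieferich primes.

To return to $p$-adic zeros we need the first condition in~\eqref{ehensel} as
well. Here we use the Riemann hypothesis for Dedekind zeta functions (ERH). A
proof of it was released this month~\cite{ERH}; we keep it in the statements to
show where it enters. Call $p$ \textit{admissible} if $P$ modulo $p$ is
separable and reducible, and has exactly one irreducible factor of even degree.

\begin{theorem}\label{thzeros}
Assume ERH. Suppose that $k\ge3$ and that $P$ has Galois group $S_k$, and fix
$s\ge1$. Then $U$ has at least $s$ irrational $p$-adic zeros for all admissible
non-Wieferich primes $p$ outside a set of density zero.
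\end{theorem}

\begin{corollary}\label{cor}
Assume ERH and let $k\ge10^4$. For every non-zero integer sequence satisfying
the $k$-bonacci recurrence, the primes at which there is no Marques--Lengyel
formula have lower density at least
$$
\frac{\log(k/2)}{\sqrt{8k}}-\frac{24\log(13k)}k>0 .
$$
\end{corollary}

So the analogue of the second assertion of Conjecture~\ref{conj} holds in every
large order, whatever the initial values. We do not obtain
Conjecture~\ref{conj} itself; Section~\ref{sopen} says what is missing.

\paragraph{Plan of the article}
Section~\ref{sunit} states the main inequality and Section~\ref{sdet} proves
it. Theorems~\ref{thtrib} and~\ref{thk} follow in Section~\ref{sproofs}.
Section~\ref{szeros} contains the proofs of Theorem~\ref{thzeros} and
Corollary~\ref{cor}.

From~\cite{Mat,Ba} we take the idea of counting Wieferich primes by the rank
that a fixed matrix loses modulo each of them. Our matrix is different: it
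comes from Hermite--Pad\'e approximation to two logarithms at many points.
Estimating such a determinant by radii at all places is in the tradition of
P\'olya and Bertrandias; see~\cite{BC,CDT}.

\paragraph{A convention}
Densities are natural densities relative to the set of all primes. For a place
$v$ of a number field $L$, the absolute value $|\cdot|_v$ extends a standard
one on $\Q$, and $d_v=[L_v:\Q_v]/[L:\Q]$. We write $a^+=\max(a,0)$.

\section{Wieferich primes and the unit equation}\label{sunit}

Fix a non-zero integer $b$ and a number field $L$. For an odd prime $p$ put
$$
\calL_p(X)=\frac{X^p+(b-X)^p-b}{p}\in\Z[X].
$$
For $b=1$ this is, modulo $p$ and up to sign, the classical truncated
logarithm. Heath-Brown~\cite{HB} exploited its resemblance to the logarithm at
one prime; we do so at all primes together.

\begin{lemma}\label{lwief}
Let $p$ be odd and unramified in $L$, and let $x\in\calO_L$. If
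$x^h\equiv(b-x)^h\equiv1\pmod{p^2}$ for some $h\ge1$ prime to $p$, then
$\calL_p(x)\equiv0\pmod p$.
\end{lemma}

\begin{proof}
Work in a completion above $p$, with Frobenius automorphism $\phi$. The
hypothesis gives $x\equiv\omega\pmod{p^2}$ for a root of unity $\omega$ of
order prime to $p$. Hence $x^p\equiv\omega^p=\phi(\omega)\equiv\phi(x)$ modulo
$p^2$. The same holds for $b-x$, and $\phi(x)+\phi(b-x)=b$.
\end{proof}

Let $\calX\subset\calO_L\setminus\{0,b\}$ be finite and non-empty, and let
$$
\calW=\{p\text{ odd}:\ \calL_p(x)\equiv0\ (\mathrm{mod}\ p)
\text{ for all }x\in\calX\}.
$$
We call $0,b,\infty$ the \textit{cusps}. The set of \textit{marked points} is
$\calY=\calX$; when $b=1$ we also allow $\calY=\calX\cup\{0,1,\infty\}$. The
local parameter at $y$ is $t_y=X-y$, or $t_\infty=1/X$. To each $y\in\calY$ and
each place $v$ of $L$ we attach a radius $R_{y,v}$.

\begin{itemize}
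\item If $v$ is finite, $R_{\infty,v}=1$, and for $y\ne\infty$
$$R_{y,v}=\min\{|y-y'|_v:\ y'\in\calX\cup\{0,b\},\ y'\ne y\}.$$
\item If $v$ is infinite, embed $L$ in $\C$ accordingly. Choose pairwise
disjoint domains $\Omega_y\ni y$ in the Riemann sphere, with $\Omega_y$
containing no cusp different from $y$, and with a biholomorphic map
$s_y=t_y+O(t_y^2)$ from $\Omega_y$ onto a disk $|s|<R_{y,v}$ of finite radius.
\end{itemize}
Take real numbers $r_y\ge0$ with $r_y\ge-\sum_vd_v\log R_{y,v}$, and put
\begin{equation}\label{eweights}
w_y=\frac1{r_y+9/4}\quad(y\in\calX),\qquad
w_y=\frac4{r_y+15/4}\quad(y\text{ a cusp}),\qquad w=\sum_{y\in\calY}w_y .
\end{equation}

\begin{theorem}\label{thmain}
As $M\to\infty$, we have
$$
\sum_{p\in\calW}(M-p)^+\log p\le\Bigl(\frac3w+o(1)\Bigr)M^2 .
$$
\end{theorem}

\begin{corollary}\label{cdens}
The set $\calW$ has upper density at most $12/w$, and its complement has lower
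density at least $1/2-3/w$.
\end{corollary}

\begin{proof}
For the first claim use $M-p\ge M/2$ when $p\le M/2$. For the second use
$M-p\le M$ and $\sum_p(M-p)^+\log p\sim M^2/2$.
\end{proof}

\section{An interpolation determinant}\label{sdet}

In this section we prove Theorem~\ref{thmain}. We may assume that $w>6$, since
otherwise it follows from the prime number theorem. Implied constants may
depend on all the data of Section~\ref{sunit}.

Let $M$ be a large integer. Choose integers $m_y=Mw_y/w+O(1)$ with sum $M$. Let
$V$ be the space of rational functions over $L$ with a pole of order at most
$m_y$ at each $y\in\calY$ and no other pole. It has dimension $M+1$, and we use
the basis
\begin{equation}\label{ebasis}
1,\qquad t_y^{-i}\quad(y\in\calY,\ 1\le i\le m_y).
\end{equation}

At each marked point $y$, writing $t=t_y$, we fix primitives $l_1$ of $1/X$ and
$l_2$ of $1/(X-b)$:
$$
\begin{array}{c|cccc}
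y&x\in\calX&0&1&\infty\\ \hline
l_1&\log(1+t/x)&\log t&\log(1+t)&-\log t\\
l_2&\log\bigl(1-t/(b-x)\bigr)&\log(1-t)&\log t&\log(1-t)-\log t
\end{array}
$$
For $g=(g_0,g_1,g_2)\in V^3$ write
$$
F_y=g_0+g_1l_1+g_2l_2=G_y+H_y\log t,\qquad G_y,H_y\in t^{-m_y}L[[t]].
$$
Thus $H_x=0$ for $x\in\calX$, while $H_0=g_1$, $H_1=g_2$ and
$H_\infty=-g_1-g_2$. Put
$$
n_y=3m_y+13\quad(y\in\calX),\qquad
n_y=\lceil3m_y/2\rceil\quad(y\text{ a cusp}).
$$
We form a matrix whose rows are indexed by the basis of $V^3$ coming
from~\eqref{ebasis}. Its columns record, for $y\in\calY$ and $0\le j<n_y$, the
coefficient of $t^{j-m_y}$ in $G_y$, and also in $H_y$ if $y$ is a cusp. We
call $j$ the \textit{level} of the column. There are $3M+3$ rows and $3M+O(1)$
columns.

\subsection{Non-vanishing}

\begin{proposition}\label{pzero}
The matrix has rank $3M+3$.
\end{proposition}

\begin{proof}
Suppose that all these coefficients vanish for some $g\ne0$. Let
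$h_1,\dots,h_\rho$ be a basis of $\C g_1+\C g_2$, so that $0\le\rho\le2$, and
let $F=g_0+g_1\log X+g_2\log(b-X)$. The functions $1,\log X,\log(b-X)$ are
linearly independent over $\C(X)$. Hence $F,h_1,\dots,h_\rho$ are linearly
independent over $\C$, and their Wronskian $W$ is not zero. Adding constants to
the two logarithms does not change $W$. So $W$ is a rational function, and near
a marked point $y$ we may compute it with $F_y$ in place of $F$.

Define the order of $G+H\log t$ as the smaller of the orders of $G$ and $H$.
The operator $d/dX$ lowers it by at most~$1$. At any point, therefore, the
order of $W$ is at least the sum of the orders of $F,h_1,\dots,h_\rho$, minus
$3$. This gives the following lower bounds.
\begin{itemize}
\item At $x\in\calX$ the order is at least
$(2m_x+13)-\rho m_x-3=(2-\rho)m_x+10$.
\item At an unmarked cusp it is at least $-3$.
\item At a marked cusp $y$ with $H_y\ne0$ we may take $h_1=H_y$. The order is
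at least $m_y/2+m_y/2-(\rho-1)m_y-3\ge-3$.
\item At a marked cusp $y$ with $H_y=0$ we have $\rho\le1$. The order is at
least $-3$ if $\rho=0$, and at least $-m_y/2-3$ if $\rho=1$. The latter case
occurs for at most one cusp.
\end{itemize}
Elsewhere $W$ is regular. A cusp has $w_y\le16/15$, so
$\sum_{x\in\calX}w_x>6-16/5$, and $\sum_{x\in\calX}m_x>m_y/2$ for every marked
cusp $y$. In all cases the orders of $W$ have a positive sum, which is
impossible.
\end{proof}

Order the columns point by point. At each point put those of $H_y$ before those
of $G_y$, each by increasing level. Keep a column if it is not in the span of
the earlier ones, and let $\Delta\in L^\times$ be the resulting maximal minor.
Only $O(1)$ columns are discarded. Every column is a combination of kept
columns that come no later, so
\begin{equation}\label{etriang}
\text{\it $\Delta$ is unchanged if multiples of earlier columns are added to
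later ones.}
\end{equation}

\subsection{The first estimate}

Put $\gamma_y=3$ for $y\in\calX$ and $\gamma_y=3/4$ for a cusp. Add up the
exponents $i$ of the rows $t_y^{-i}$, each of which occurs three times, and the
exponents $j-m_y$ of the kept columns at $y$. The result is
\begin{equation}\label{esum}
\gamma_ym_y^2+O(M),
\end{equation}
because $\frac32+\frac12(4-1)=3$ and $\frac32+(\frac14-1)=\frac34$.

\begin{proposition}\label{pfirst}
For every place $v$,
$$
\log|\Delta|_v\le-\sum_{y\in\calY}\gamma_ym_y^2\log R_{y,v}+o(M^2).
$$
For finite $v$ the error term is $O(M\log M)$, uniformly in $v$.
\end{proposition}

\begin{proof}
We drop $v$ from the notation and treat the basis element $1$ as $t_y^{0}$.

Let $v$ be finite. The coefficient of $t_{y'}^e$ in $t_y^{-i}$ has absolute
value at most $R_y^{-i}R_{y'}^{-e}$. For $e\le4M$, the coefficient of
$t_{y'}^e$ in the power series part of $l_1$ or $l_2$ is at most
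$4MR_{y'}^{-e}$. So an entry in a row $t_y^{-i}$ and a column $t_{y'}^e$ is at
most $4MR_y^{-i}R_{y'}^{-e}$. Now use~\eqref{esum}. The estimate is uniform
because all radii equal $1$ for all but finitely many $v$.

Let $v$ be infinite and fix $0<\theta<1$. Replace $t_y^{-i}$ by the principal
part $\psi_{y,i}$ of $s_y^{-i}$, viewed as a Laurent series in $t_y$. This
change of basis is unitriangular. By~\eqref{etriang} we may also take Laurent
coefficients with respect to $s_y$ in place of $t_y$.

Outside the curve $|s_y|=\theta^2R_y$, the function $\psi_{y,i}$ is the Cauchy
integral of $s_y^{-i}$ over that curve. The domains are disjoint, so
$|\psi_{y,i}|\ll_\theta(\theta^2R_y)^{-i}$ on each curve
$|s_{y'}|=\theta R_{y'}$, including the one with $y'=y$. The power series parts
of $l_1,l_2$ at $y'$ extend holomorphically to $\Omega_{y'}$, which is simply
connected and avoids the other cusps. By Cauchy's inequality, an entry in a row
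$\psi_{y,i}$ and a column $s_{y'}^e$ is
$$
\ll_\theta(\theta^2R_y)^{-i}(\theta R_{y'})^{-e}.
$$
Expanding the determinant and using~\eqref{esum} gives the claim with error
$O(M^2\log(1/\theta))+O_\theta(M\log M)$. Finally let $\theta\to1$.
\end{proof}

\subsection{The second estimate}

Call $p$ \textit{good} if $p>2\sqrt M$. As $M$ is large, a good prime is odd
and unramified in $L$, all radii above it equal $1$, and $p^2>n_y$ for all $y$.
Put
$$
E(p)=\sum_{y\in\calX}\bigl((n_y-p)^++(n_y-2p)^+\bigr)
+\sum_{y\in\calY\setminus\calX}\bigl(2(n_y-p)^++(n_y-2p)^+\bigr).
$$

\begin{proposition}\label{psecond}
Let $\gp$ be a prime of $L$ above a good prime $p$. Then
$\nu_\gp(\Delta)\ge-E(p)$. If $p\in\calW$, then
$\nu_\gp(\Delta)\ge(M-p)^+-E(p)$.
\end{proposition}

\begin{proof}
Let $\Pi=\prod_{y\ne\infty}(X-y)^{m_y}$. The marked points are distinct modulo
$\gp$. By partial fractions, the basis~\eqref{ebasis} and the functions
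$X^i/\Pi$ with $0\le i\le M$ generate the same $\calO_\gp$-module. For $h$ in
this module, $t_y^{m_y}h\in\calO_\gp[[t_y]]$.

We modify the columns in two steps.
\begin{enumerate}
\item At each marked cusp and each level $j\ge p$, add $1/p$ times the column
of $H_y$ to the column of $G_y$.
\item Multiply every column of level $j\ge p$ by $p$. Multiply the columns of
$G_y$ of level $j\ge2p$ by $p$ once more.
\end{enumerate}
The first step preserves $\Delta$, and the second raises its valuation by at
most $E(p)$. The coefficients of $l_1,l_2$ are integral in degrees below $p$,
and have valuation at least $-1$ in degrees below $p^2$. So the new matrix is
integral, which proves the first claim.

Now let $p\in\calW$ and $p\le M$. The $M-p+1$ triples
\begin{equation}\label{erows}
\frac{X^i}{\Pi}\bigl(\calL_p(X),\,-X^p,\,-(b-X)^p\bigr)\qquad(0\le i\le M-p)
\end{equation}
are part of a basis of the $\calO_\gp$-module of rows, as their second
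components show. It suffices to prove that their rows in the new matrix vanish
modulo $\gp$.

For these rows $t^{m_y}F_y$ is an integral power series times
$$
\calL_p(X)-X^pl_1-(b-X)^pl_2\qquad(\text{multiplied by $t^p$ if }y=\infty).
$$
Write this last expression as $G+H\log t$. The series $H$ is integral, and the
coefficients of $G$ in degrees below $p^2$ have valuation at least $-1$. In
view of the two steps above, we need only check that
\begin{itemize}
\item[(a)] in degrees below $p$, the coefficients of $G$ and $H$ are divisible
by $p$;
\item[(b)] in degrees below $2p$, the coefficients of $G+H/p$ are integral.
\end{itemize}
Both properties survive multiplication by an integral power series. We use
\begin{align}
(1+t)^p&\equiv1+p\log(1+t)\pmod{p^2}&&\text{in degrees below }p,\label{eone}\\
(1+t)^p\log(1+t)&\equiv t^p/p\pmod{\Z_p[[t]]}&&\text{in degrees below }2p.
\label{etwo}
\end{align}

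At $x\in\calX$ we have $H=0$. In degrees below $p$, \eqref{eone} gives
$$
\calL_p(X)\equiv\calL_p(x)+x^pl_1+(b-x)^pl_2\pmod\gp,
$$
so $G\equiv\calL_p(x)\equiv0$. This is (a). By~\eqref{etwo}, the non-integral
parts of $X^pl_1$ and $(b-X)^pl_2$ in degrees below $2p$ are $t^p/p$ and
$-t^p/p$. They cancel, which is (b).

At marked cusps $b=1$. Put $K(t)=\calL_p(t)-(1-t)^p\log(1-t)$. Then $(G,H)$
equals
$$
\bigl(K(t),\,-t^p\bigr),\qquad\bigl(K(-t),\,t^p\bigr),\qquad
\bigl(-K(t),\,1-(1-t)^p\bigr)
$$
at $0$, $1$ and $\infty$ respectively. By~\eqref{eone}, $K\equiv0\pmod p$ in
degrees below $p$. By~\eqref{etwo}, $K-t^p/p$ is integral in degrees below
$2p$. So (a) and (b) hold in all three cases.
\end{proof}

\subsection{Proof of Theorem~\ref{thmain}}

Apply the product formula to $\Delta$. Use Proposition~\ref{psecond} above the
good primes, and Proposition~\ref{pfirst} at the remaining $O(\sqrt M)$ places.
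The primes of $\calW$ that are not good contribute $o(M^2)$ to the left side
below, so
$$
\sum_{p\in\calW}(M-p)^+\log p\le
\sum_y\gamma_ym_y^2r_y+\sum_pE(p)\log p+o(M^2).
$$
By the prime number theorem, $\sum_p(n-p)^+\log p\sim n^2/2$ and
$\sum_p(n-2p)^+\log p\sim n^2/4$. Up to $o(M^2)$, a point of $\calX$ and a
marked cusp therefore contribute respectively
$$
3m_y^2r_y+\tfrac34(3m_y)^2\qquad\text{and}\qquad
\tfrac34m_y^2r_y+\tfrac54\bigl(\tfrac32m_y\bigr)^2 .
$$
By~\eqref{eweights} both equal $3m_y^2/w_y$. The sum over $y$ is
$3M^2/w+O(M)$.\qed

\section{The proofs of Theorems~\ref{thtrib} and~\ref{thk}}\label{sproofs}

In both proofs $L$ is the splitting field of $P_k$. We begin with the easier
one.

\begin{proof}[Proof of Theorem~\ref{thk}]
We may assume that $k\ge10$. Put $\varphi(X)=X^k(2-X)$, so that
$(X-1)P_k(X)=1-\varphi(X)$. Every root $\lambda$ of $P_k$ is a unit with
$|\lambda|<2$ and $2-\lambda=\lambda^{-k}$. Take $b=2$, and let $\calY=\calX$
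be the set of roots. By Lemma~\ref{lwief}, every Wieferich prime belongs to
$\calW$.

The finite critical values of $\varphi$ are $0$ and
$$
\varphi\Bigl(\frac{2k}{k+1}\Bigr)\ge\frac{2^{k+1}}{e(k+1)}>2 .
$$
Hence $\varphi$ maps each component of $\{|\varphi-1|<1\}$ biholomorphically
onto the disk, and no component contains a cusp. At the infinite places take
these components as the domains, so that
$R_{\lambda,v}=|\varphi'(\lambda)|_v^{-1}$. At the finite places
$$
R_{\lambda,v}\ge|P_k'(\lambda)|_v\ge|\varphi'(\lambda)|_v .
$$
Now $\varphi'(\lambda)$ is a unit times $2k-(k+1)\lambda$. By the product
formula we may take $r_\lambda=2\log(4k+2)$. Since $e^{9/8}(4k+2)\le13k$ for
$k\ge10$,
$$
w=\frac k{2\log(4k+2)+9/4}\ge\frac k{2\log(13k)} .
$$
The right side exceeds $6$ for $k\ge85$. Corollary~\ref{cdens} completes the
proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thtrib}]
Now $L$ is totally complex of degree $6$, so its unit group has rank $2$. The
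roots $\lambda_i$ generate a subgroup of rank $2$ (see the start of
Section~\ref{szeros}), hence of finite index. Take $b=1$. If $x$ and $1-x$ are
units of $L$ for every $x\in\calX$, then Lemma~\ref{lwief} puts all but
finitely many Wieferich primes in $\calW$.

\smallskip\noindent\textit{The points.}
Consider
$$
J(X)=\frac{(X^2-X+1)^3}{X^2(X-1)^2}=\frac{(u-1)^3}{u-2},\qquad u=X+\frac1X .
$$
Its fibers are the orbits of the group $\mathfrak S$ of order $6$ generated by
$X\mapsto1-X$ and $X\mapsto1/X$. Its critical values are $0$, $27/4$ and
$\infty$. If $J(x)$ is an algebraic integer, then $x$ and $1-x$ are units. Let
$$
\calX=J^{-1}\bigl(\{4,-2\lambda_1,-2\lambda_2,-2\lambda_3\}\bigr),\qquad
\calY=\calX\cup\{0,1,\infty\}.
$$
We claim that the $24$ points of $\calX$ lie in $L$. The numbers
$\beta_i=1+1/\lambda_i$ are the roots of $X^3-2X^2+2X-2$. Thus
$\sum\beta_i^2=0$ and $\prod\beta_i=2$, and one checks that
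$\beta_i^3=2\lambda_i$. For $x=-\beta_1/\beta_2$ this gives
$x+1/x=\lambda_3$. The identities
$$
(\lambda-1)^3=2\lambda^{-2},\qquad 2-\lambda=\lambda^{-3},\qquad
\lambda+1=\lambda^2(\lambda-1)
$$
then show that $J(x)=-2\lambda_3$ and $J(-x^2)=4$. Permuting the indices proves
the claim.

\smallskip\noindent\textit{The finite places.}
Let $\nu$ be a valuation of $L$ above a prime $q$, with $\nu(q)=1$. For
$x,y\in\calX$ in different fibers, factoring $J(X)-J(y)$ gives
\begin{equation}\label{ediff}
\sum_{\sigma\in\mathfrak S}\nu(x-\sigma y)=\nu\bigl(J(x)-J(y)\bigr).
\end{equation}
Within a fiber, $y-\sigma y$ is a unit times $y^2-y+1$ if $\sigma$ has order
$3$. For the three involutions it is a unit times $y+1$, $y-2$ or $2y-1$. The
square of the product of these three numbers is $(4J(y)-27)y^2(y-1)^2$. Hence
\begin{equation}\label{esame}
\nu(y-\sigma y)=\frac{\nu(J(y))}3\ \ (\sigma\text{ of order }3),\quad
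\sum_{\sigma\text{ of order }2}\nu(y-\sigma y)=\frac{\nu(4J(y)-27)}2 .
\end{equation}
We have $4\cdot4-27=-11$ and
$$
\prod_i(27+8\lambda_i)=11\cdot47^2,\qquad\prod_i(2+\lambda_i)=11,\qquad
\prod_{i<j}(\lambda_i-\lambda_j)^2=-44 .
$$
So two distinct points $x,y\in\calX$ can be congruent only above $2$, $11$ or
$47$.

For $q=2$ we have $\nu(x-y)\le2/3$. Within a fiber this follows
from~\eqref{esame}. Next, $\nu(\lambda_i-1)=1/3$, so the value of the
discriminant forces $\nu(\lambda_i-\lambda_j)=1/3$. The right side
of~\eqref{ediff} is therefore at most $4/3$. If $\nu(x-y)>2/3$, the two terms
with $\sigma$ of order $3$ are at least $1/3$ each, a contradiction.

For $q=11$ we have $\nu(x-y)\le1/2$. This is immediate from \eqref{ediff}
and~\eqref{esame}, except when $J(x)=-2\lambda_i$ and $J(y)=4$, or vice versa.
In that case $\nu$ is positive on exactly one of $y+1$, $y-2$, $2y-1$, so
$\nu(y-\sigma y)=1/2$ for some involution $\sigma$. If $\nu(x-y)>1/2$, the left
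side of~\eqref{ediff} exceeds $1$, while the right side is at most $1$.

For $q=47$ only pairs in one fiber $J=-2\lambda_i$ matter, and for them
$\nu(x-y)\le\nu(27+8\lambda_i)/2$.

Altogether, the finite places contribute to $-\sum_vd_v\log R_{x,v}$ at most
$$
\tfrac23\log2+\tfrac12\log11\quad(J(x)=4),\qquad
\tfrac23\log2+\tfrac12\log11+\tfrac13\log47\quad(J(x)\ne4).
$$

\smallskip\noindent\textit{The infinite places.}
The numbers $-2\lambda_i$ are $-3.6785\ldots$ and
$0.8392\ldots\pm1.2125\ldots\sqrt{-1}$. Take open disks of radius $3.07$ about
the real one, of radius $1.2$ about the other two, and of radius $2.18$ about
$4$. These four disks are disjoint and lie in $0<|J|<27/4$. Our domains are the
components of their preimages under $J$, together with the three components of
$\{|J|>27/4\}$.

At a cusp $J\sim t_y^{-2}$, so the radius is $(27/4)^{-1/2}$. At $x\in\calX$
the radius is that of the corresponding disk divided by $|J'(x)|_v$. The number
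$J'(x)^6$ is a unit times $J(x)^4(4J(x)-27)^3$. Hence
$\sum_{v\mid\infty}d_v\log|J'(x)|_v$ equals
$$
\tfrac43\log2+\tfrac12\log11\quad(J(x)=4),\qquad
\tfrac23\log2+\tfrac16\log11+\tfrac13\log47\quad(J(x)\ne4).
$$
Each $\lambda_i$ is real at exactly one of the three infinite places.

\smallskip\noindent\textit{Conclusion.}
Adding up, we bound $-\sum_vd_v\log R_{y,v}$ by
\begin{align*}
\log\frac{44}{2.18}&<3.01&&\text{for the $6$ points with }J=4,\\
\frac13\log\frac{2^4\cdot11^2\cdot47^2}{3.07\cdot1.2^2}&<4.6
&&\text{for the other $18$ points of }\calX,\\
\frac12\log\frac{27}4&<0.96&&\text{for the $3$ cusps}.
\end{align*}
With these values of $r_y$,
$$
w=\frac6{5.26}+\frac{18}{6.85}+\frac{12}{4.71}>6.316,\qquad
\frac12-\frac3w>\frac1{40}.
$$
It remains to apply Corollary~\ref{cdens}.
\end{proof}

\section{Detecting irrational zeros}\label{szeros}

In this section $P$ has degree $k\ge3$, splitting field $L$ and Galois group
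$S_k$. The coefficients $c_i$ are permuted like the roots, so none of them is
zero. The multiplicative relations among the roots span an $S_k$-stable
subspace of $\Q^k$ containing $(1,\dots,1)$. It is not all of $\Q^k$, since
$L/\Q$ is not abelian, so it is a line. In particular, the ratios
$\lambda_i/\lambda_k$ with $i<k$ are multiplicatively independent.

Fix $\sigma\in S_k$ with exactly one cycle of even length $m$, where $m<k$.
These are the Frobenius elements of admissible primes. The even cycle splits
into two orbits of $\sigma^2$. Put $e_i=1$ on one of them, $e_i=-1$ on the
other, and $e_i=0$ off the cycle. The unit
$$
\alpha=\prod_i\lambda_i^{e_i}
$$
is not a root of unity, and $\sigma\alpha=\alpha^{-1}$.

Let $\gp\mid p$ be a prime of $L$ with Frobenius $\sigma$. Then $\alpha$
reduces into the group $\mu_{p+1}$ of $(p+1)$th roots of unity. Let $m'$ be the
product of the odd cycle lengths, and put
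$$
D=(1-p+p^2-\dots-p^{m-1})(1+p+\dots+p^{m'-1}).
$$
The second factor is $1$ modulo $p+1$, and $p^{m'}-1$ divides $D$. Hence
\begin{equation}\label{emove}
\lambda_i^D\equiv\alpha^{e_i}\pmod\gp\qquad(i=1,\dots,k).
\end{equation}
Along a progression of difference $D$, the congruence $U(n)\equiv0$ thus
becomes a quadratic equation for a power of $\alpha$. J\"arviniemi~\cite{Ja}
used a reduction of this kind, also under ERH, to find prime divisors of
generic recurrences.

\subsection{The order of $\alpha$}

The following lemma is proved by Hooley's method~\cite{Ho}. It is our only use
of ERH.

\begin{lemma}\label{lindex}
For every $\eps>0$ there is $d\ge1$ with the following property. For $p$
outside a set of upper density at most $\eps$, and every $\gp\mid p$ with
Frobenius $\sigma$, the index of $\langle\alpha\rangle$ in $\mu_{p+1}$ divides
$d$.
\end{lemma}

\begin{proof}
Take $d=\operatorname{lcm}(1,\dots,T)$. If the index does not divide $d$, it is
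divisible by a prime power $q>T$. We count such $p\le x$ in three ranges of
$q$.

Let $q\le\sqrt x/\log^3x$. The field $L^{\sigma^2}(\mu_q,\alpha^{1/q})$ is
Galois over $L^\sigma$, of degree $\gg q^2$ by Kummer theory. The prime of
$L^\sigma$ below $\gp$ has norm $p$. Its Frobenius acts as $\sigma$ on
$L^{\sigma^2}$, and it inverts $\mu_q$ and $\alpha^{1/q}$, because these reduce
into $\mu_{p+1}$. At most one automorphism does so. The Chebotarev theorem
under ERH \cite[Th\'eor\`eme~4]{Se} bounds the number of such $p$ by
$O(\pi(x)/q^2+\sqrt x\log x)$. The sum over $q$ is $O(\pi(x)/T)+o(\pi(x))$.

For $\sqrt x/\log^3x<q\le\sqrt x\log x$ we use only $p\equiv-1\pmod q$. The
Brun--Titchmarsh inequality gives $O(\pi(x)\sum1/q)=o(\pi(x))$ primes.

If $q>\sqrt x\log x$, then $p$ divides the norm of
$\prod_{1\le j\le2\sqrt x/\log x}(\alpha^j-1)$. This non-zero integer has
$O(x/\log^2x)$ prime factors.

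It remains to take $T$ large.
\end{proof}

\subsection{Points in general position}

Fix $d\ge1$. Let $\calH\subset\overline\Q^k$ be the space $\sum c_ix_i=0$, of
dimension $k-1\ge2$. For $r\in\Z$ put
$$
\Phi_r(X)=\sum_ic_i\lambda_i^rX^{d(1+e_i)}=A_rX^{2d}+B_rX^d+C_r .
$$
The automorphism $\sigma$ exchanges $A_r$ and $C_r$ and fixes $B_r$. A non-zero
root $\eta$ of $\Phi_r$ gives a point
$$
\mathbf x(r,\eta)=\bigl(\lambda_i^r\eta^{de_i}\bigr)_{1\le i\le k}\in\calH .
$$

\begin{lemma}\label{lgeneral}
Let $F\supset L$ be a number field, and let finitely many hyperplanes of
$\calH$ defined over $F$ be given. For some $r$, the polynomial $\Phi_r$ is
irreducible of degree $2d$ over $F$, and no point $\mathbf x(r,\eta)$ lies on
any of these hyperplanes.
\end{lemma}

\begin{proof}
We use a case of Zannier's irreducibility theorem \cite[Theorem~1]{Za}. Let
$\xi_1,\dots,\xi_n\in F^\times$ be multiplicatively independent, and let
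$\Psi\in F[Y_1,\dots,Y_n,X]$ have positive degree in $X$. If
$\Psi(Y_1^h,\dots,Y_n^h,X)$ is absolutely irreducible for all $h\ge1$, then
$\Psi(\xi_1^r,\dots,\xi_n^r,X)$ is irreducible over $F$ for infinitely many
$r$.

Take $\xi_i=\lambda_i/\lambda_k$ and $\Psi=\sum_ic_iY_iX^{d(1+e_i)}$ with
$Y_k=1$. A diagonal form in at least three variables is absolutely irreducible,
and the coefficients $c_iX^{d(1+e_i)}$ have no common factor. So the hypothesis
holds, and $\Phi_r$ is irreducible for infinitely many $r$. By the
Skolem--Mahler--Lech theorem, $A_r\ne0$ for all but finitely many of them.

For such $r$, suppose that $\mathbf x(r,\eta)$ lies on the hyperplane
$\sum a_ic_ix_i=0$, where the $a_i\in F$ are not all equal. This reads
$A_r'\eta^{2d}+B_r'\eta^d+C_r'=0$, where the primed coefficients have $a_ic_i$
in place of $c_i$. As $\eta^d$ is quadratic over $F$, we get
$A_r'B_r-A_rB_r'=C_r'B_r-C_rB_r'=0$. In other words, both sums
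$$
\sum_{e_i=1,\ e_j=0}(a_i-a_j)c_ic_j(\lambda_i\lambda_j)^r,\qquad
\sum_{e_i=-1,\ e_j=0}(a_i-a_j)c_ic_j(\lambda_i\lambda_j)^r
$$
vanish. At least one of them is a non-zero non-degenerate recurrence in $r$, so
this happens for only finitely many $r$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thzeros} and Corollary~\ref{cor}}

\begin{proof}[Proof of Theorem~\ref{thzeros}]
It suffices to treat the primes whose Frobenius class is that of $\sigma$. Fix
$\eps>0$ and take $d$ from Lemma~\ref{lindex}.

Let $\Gamma\subset(\overline\Q^\times)^k$ be the group of points having a
positive power in the group generated by $(\lambda_1,\dots,\lambda_k)$. It has
rank $1$. By \cite[Theorem~1.1]{ESS}, the equation $\sum c_ix_i=0$ has, up to
proportionality, only finitely many solutions in $\Gamma$ with no vanishing
proper subsum. Hence $\Gamma\cap\calH$ is covered by finitely many hyperplanes
of $\calH$, which we call \textit{special}. Let $F_0\supset L$ be a finite
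Galois extension of $\Q$ over which they are defined.

We construct fields $F_j$ and points $\mathbf x_j=\mathbf x(r_j,\eta_j)$
inductively. Apply Lemma~\ref{lgeneral} over $F_{j-1}$, avoiding the special
hyperplanes and one hyperplane through each set of at most $k-2$ earlier
points. Let $F_j$ be the Galois closure of $F_{j-1}(\eta_j)$ over $\Q$. Then no
$\mathbf x_j$ lies on a special hyperplane, and any $k-1$ of the $\mathbf x_j$
form a basis of $\calH$. Since $\Phi_{r_j}\in L[X]$, we have
$[F_j:F_{j-1}]\le Z$, where $Z=((2d)!)^{k!}$.

The polynomial $\Phi_{r_j}$ is irreducible over $F_{j-1}$, and $\eta_j^{-1}$ is
a root of $\sigma\Phi_{r_j}$. So every automorphism of $F_{j-1}$ extending
$\sigma$ has an extension to $F_j$ that inverts $\eta_j$. Choose an extension
$\tau$ of $\sigma$ to $F_n$ uniformly at random. Given its restriction to
$F_{j-1}$, it inverts $\eta_j$ with probability at least $1/Z$. We fix $n$ so
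large that, with probability at least $1-\eps$, it inverts at least $s+k-2$ of
$\eta_1,\dots,\eta_n$.

Now apply the Chebotarev theorem to $F_n$. Outside a set of upper density at
most $2\eps$, a prime $p$ in our class satisfies Lemma~\ref{lindex} and lies
below a prime $\gP$ of $F_n$ whose Frobenius is such a $\tau$. Discarding
finitely many $p$, we may assume that $p\nmid2k$ and that the $c_i$ and
$\eta_j$ are units at $\gP$. We may also assume that the two general position
properties of the $\mathbf x_j$ persist modulo $\gP$.

If $\tau$ inverts $\eta_j$, then $\eta_j$ reduces into $\mu_{p+1}$, so
$\eta_j^d$ is congruent to a power of $\alpha$. By~\eqref{emove} there is
$\ell_j\in\{0,\dots,N-1\}$ with
$$
(\lambda_1^{\ell_j},\dots,\lambda_k^{\ell_j})\equiv\mathbf x_j\pmod\gP .
$$
These $\ell_j$ are distinct, and $p\mid U(\ell_j)$.

Suppose that $p$ is not Wieferich, and put $q_i=(\lambda_i^N-1)/p$. The Galois
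group permutes the $q_i$, so they do not all vanish modulo $\gP$. Their sum
does vanish, because $\prod\lambda_i^N=1$. Hence they are not all congruent,
and the form $\sum c_iq_ix_i$ is non-zero on the reduction of $\calH$. It
therefore vanishes at no more than $k-2$ of the reduced $\mathbf x_j$. Since
$$
\frac{U(\ell+N)-U(\ell)}p=\sum_ic_iq_i\lambda_i^\ell,
$$
at least $s$ of the $\ell_j$ satisfy~\eqref{ehensel}. For each of them
$f_{\ell_j}$ has a zero $z\in\Z_p$.

If $z$ were rational, the point
$\bigl(\lambda_i^{\ell_j}\exp(z\log\lambda_i^N)\bigr)_i$ would belong to
$\Gamma\cap\calH$, and so to a special hyperplane. But it is congruent to
$\mathbf x_j$ modulo $\gP$, which is a contradiction. So all $s$ zeros are
irrational. Since $\eps$ was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The Galois group of $P_k$ is $S_k$, by Martin~\cite{Mar} for even $k$ and
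Garmi~\cite{Ga} in general. The proportion of permutations of $j$ letters with
only odd cycles is $4^{-h}\binom{2h}h$, where $h=\lfloor j/2\rfloor$. This is
at least $1/\sqrt{2j}$. By the Chebotarev theorem, the admissible primes have
density at least
$$
\sum_{\substack{2\le m<k\\ m\text{ even}}}\frac1{m\sqrt{2(k-m)}}
\ge\frac{\log(k/2)}{\sqrt{8k}} .
$$
Remove the Wieferich primes using Theorem~\ref{thk}, and apply
Theorem~\ref{thzeros} with $s=1$. At $k=10^4$ the two terms in the corollary
are $0.0301\ldots$ and $0.0282\ldots$, and their ratio increases with $k$.
\end{proof}

\section{Open questions}\label{sopen}

For the Tribonacci polynomial the admissible primes have density $1/2$. If its
Wieferich primes were known to have upper density below $1/2$,
Theorem~\ref{thzeros} would give the second assertion of Conjecture~\ref{conj}
for all initial values. Theorem~\ref{thtrib} is too weak for this.

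Our results do not cover $4\le k\le84$, and they do not give density zero for
the Wieferich primes of any single polynomial. They also say nothing about the
first assertion of Conjecture~\ref{conj}, which asks for primes at which
unexpected zeros are absent.

\end{document}
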